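\documentclass[reqno,12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\re}{\mathbb{R}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Op}{\mathrm{Op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{ass}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[The Schwinger--DeWitt formula]{Zeta determinants and the Schwinger--DeWitt formula on asymptotically Minkowski spacetimes}
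\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In this paper, we construct the zeta-regularized determinant of a wave operator on an asymptotically Minkowski spacetime. We work in Lorentzian signature and assume no smallness, symmetry or analyticity. We prove the Schwinger--DeWitt formula, which expresses the probability that no particle is created through this determinant, for both scalar and Dirac fields. For scalar fields, the inverse of the determinant is the vacuum amplitude of a unitary and causal scattering matrix. Moreover, the Einstein--Hilbert action is obtained from a residue of the zeta function.
\end{abstract}
\maketitle

\section{Introduction}

Let $n\geq1$ and $d=n+1$. We write $x=(t,y)\in\re\times\re^n$, and we denote the Minkowski metric and its wave operator by
\[
g_0=-dt^2+dy_1^2+\dots+dy_n^2,\qquad P_0=\pa_t^2-\Delta_y .
\]
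For $\mu>0$, we measure perturbations in the space
\[
\mathcal B^{-\mu}=\{a\in C^\infty(\re^d)\mid |\pa^\alpha a(x)|\leq C_\alpha\jap{x}^{-\mu}\ \text{for all }\alpha\},
\]
which contains the symbol class $S^{-\mu}$ used in \cite{Ta}.

\begin{defn}
An asymptotically Minkowski wave operator on $L^2(\re^d;\co^r)$ is an operator
\begin{equation}\label{P}
P=\sum_{j,l}g^{jl}(x)D_jD_l+\sum_jv^j(x)D_j+v(x),\qquad D_j=-i\pa_{x_j},
\end{equation}
where $g$ is a Lorentzian metric, $v^j$ and $v$ are $r\times r$ matrices, and $g^{jl}-g_0^{jl}$, $v^j$, $v$ belong to $\mathcal B^{-\mu}$. Its domain is $\{u\in L^2\mid Pu\in L^2\}$.
\end{defn}

There are two main examples. The first is the scalar operator $-\Box_g$, possibly coupled to real electromagnetic and scalar potentials in $\mathcal B^{-\mu}$. The second is $P=-\mathsf D^2$, where $\mathsf D$ is the Dirac operator of $g$, possibly coupled to such an electromagnetic potential (see subsection \ref{Dirac}). Both are conjugated by $|g|^{1/4}$, so that they act on the standard $L^2$-space.

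In Quantum Field Theory, the Feynman propagator $(P+m^2-i0)^{-1}$ is attached to the lines of a diagram, and a closed loop gives a determinant. Schwinger \cite{Sc} and DeWitt \cite{DeW} predicted that the vacuum-to-vacuum amplitude of a charged scalar field is
\begin{equation}\label{SD}
\langle \mathrm{out}\,|\,\mathrm{in}\rangle=\det(P+m^2-i0)^{-1},
\end{equation}
and that the exponent is $\frac12$ for a Dirac field. This formula underlies the theory of the one-loop effective action and of pair creation; see \cite[Chapter 6]{BD}. The determinant is usually defined by a zeta function after a passage to Riemannian signature \cite{Ha}, but a general time-dependent metric has no Riemannian counterpart.

Much is known about each side of \eqref{SD}. On the spectral side, the scalar operator is essentially self-adjoint \cite{V,NT}. Taira \cite{Ta} proved the limiting absorption principle, and he identified the boundary value of the resolvent with the propagator of G\'erard and Wrochna \cite{GW}. Dang and Wrochna \cite{DW} showed that the local density $(P-i\varepsilon)^{-s}(x,x)$ is meromorphic in $s$ and computed its residues. This was extended to Dirac operators on small perturbations of Minkowski space in \cite{DVW}, and to odd dimensions and other signatures in \cite{SK}. These results concern local quantities, whereas a determinant depends on the nonlocal part of the density and on its integral over the whole spacetime.

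On the quantum side, Wald \cite{Wa} constructed the scattering matrix for compactly supported perturbations of the metric, up to a phase. Buchholz and Fredenhagen \cite{BF} proved by a cohomological argument that the phases can be chosen causally, and Strohmaier \cite{St} relates the scattering matrix to the stress-energy tensor. See also \cite{Mo} for asymptotically flat spacetimes, and \cite{De} for renormalized Fredholm determinants of potentials on flat space. As far as we know, a spectral determinant has not been constructed on these spacetimes, and \eqref{SD} has remained formal.

This article has the following aims:
\begin{itemize}
\item We construct the global zeta function of $P$ and the determinant $\Det(P-z)$, and we show that the determinant has boundary values at $z=-m^2$.
\item We prove that its modulus gives the probability that no pair is created, for scalar and Dirac fields.
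\item For scalar fields, we prove \eqref{SD} including the phase: the scattering matrix normalized by \eqref{SD} is unitary and causal.
\end{itemize}

\subsection{Main results}

We impose two assumptions throughout.

\begin{ass}\label{A1}
We have $\mu>d$, and $t$ is a time function: $g^{-1}(dt,dt)<0$ everywhere.
\end{ass}

\begin{ass}\label{A2}
There is a constant Hermitian matrix $J$ with $J^2=1$ such that $JP$ is symmetric on $C_c^\infty(\re^d;\co^r)$.
\end{ass}

We have $J=1$ in the scalar case and $J=\gamma^0$ in the Dirac case.

We call $z\in\co_+$ \emph{regular} if the ray $z+i[0,\infty)$ lies in the resolvent set of $P$. We shall see that the resolvent is $O(1/\Im z)$ along such a ray. Hence the complex powers are defined by
\begin{equation}\label{power}
(P-z)^{-s}=\frac{N!}{\Gamma(s)\Gamma(N+1-s)}\int_0^{-i\infty}\rho^{N-s}(P-z+\rho)^{-N-1}d\rho,\quad 0<\Re s<N+1 .
\end{equation}
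This is independent of the integer $N$, and it agrees with the spectral theorem if $P$ is self-adjoint.

Let $a_j(x)$ be the traces of the heat coefficients of $P$. These are the universal local expressions for which, in Riemannian signature, the trace density of $e^{-\theta P}$ has the expansion $(4\pi\theta)^{-d/2}|g|^{1/2}\sum_ja_j\theta^j$. If $|g|^{-1/4}P|g|^{1/4}=-g^{jl}\nabla_j\nabla_l+\mathcal E$ with a connection $\nabla$, then $a_0=r$ and $a_1=\frac r6\mathrm{Scal}_g-\tr\mathcal E$; see \cite{Gi}. Set
\begin{align*}
\mathcal A_j&=\int_{\re^d}\big(a_j|g|^{\frac12}-r\delta_{j0}\big)dx,\\
\zeta_M(s,z)&=\frac{i}{(4\pi)^{d/2}}\sum_{j<M}\mathcal A_j\frac{\Gamma(s+j-\frac d2)}{\Gamma(s)}(-z)^{\frac d2-j-s}.
\end{align*}

Our first theorem constructs the determinant.

\begin{thm}\label{T1}
$(i)$ The spectrum of $P$ in $\co_+$ is a discrete set of eigenvalues, and $z$ is regular whenever $\Re z$ is bounded and $\Im z$ is large. If $J=1$, then $P$ is self-adjoint and every $z\in\co_+$ is regular.

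\noindent$(ii)$ Let $z$ be regular. For $\Re s>d$, the kernel of $(P-z)^{-s}$ is continuous, and
\[
\zeta(s,z)=\int_{\re^d}\tr\big[(P-z)^{-s}(x,x)-(P_0-z)^{-s}(x,x)\big]dx
\]
converges absolutely. It extends meromorphically to $s\in\co$. For each $M$, the function $\Gamma(s)(\zeta-\zeta_M)(s,z)$ is holomorphic in $\Re s>\frac d2-M$. In particular, $\zeta$ is holomorphic at $s=0$.

\noindent$(iii)$ The function
\[
\Det(P-z)=\exp\big(-\pa_s\zeta(0,z)\big)
\]
extends holomorphically to $\co_+$ and continuously to $\co_+\cup(-\infty,0)$. Its zeros in $\co_+$ are exactly the eigenvalues of $P$. For $M>\frac d2$, its boundary value at $z=-m^2$ satisfies
\[
\Det(P+m^2-i0)=\exp\big(-\pa_s\zeta_M(0,-m^2)+O(m^{d-2M})\big),\qquad m\to\infty .
\]
\end{thm}

\begin{rem}
For $d\geq3$, the residue of $\zeta$ at $s=\frac d2-1$ is
\[
\frac{i(\mathcal A_1+z\mathcal A_0)}{(4\pi)^{d/2}\Gamma(\frac d2-1)} .
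\]
Here $\mathcal A_1$ is the Einstein--Hilbert action $\int\mathrm{Scal}_g|g|^{1/2}dx$, multiplied by $\frac16$ for $-\Box_g$ and by $-\frac r{12}$ for $-\mathsf D^2$. The condition $\mu>d$ is the natural one, since the relative volume $\mathcal A_0$ diverges in general for $\mu=d$.
\end{rem}

To state the second theorem, fix $m>0$ and put $\omega_0=\sqrt{-\Delta_y+m^2}$. Every solution of $(P+m^2)w=0$ with Cauchy data in $H^{1/2}\oplus H^{-1/2}$ is asymptotic in this space, as $t\to\pm\infty$, to a free wave
\begin{equation}\label{free}
(2\omega_0)^{-\frac12}\big(e^{-it\omega_0}f_{1,\pm}+e^{it\omega_0}f_{2,\pm}\big),\qquad f_{j,\pm}\in L^2(\re^n;\co^r).
\end{equation}
The scattering operator is $S:(f_{1,-},f_{2,-})\mapsto(f_{1,+},f_{2,+})$. Its block $\beta=S_{12}$ is the Bogoliubov coefficient. Similarly, the equation $(\mathsf D-m)w=0$ has a unitary scattering operator, and we write $\beta_{\mathsf D}$ for its block from negative to positive energies.

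\begin{thm}[Schwinger--DeWitt formula]\label{T2}
Let $m>0$.

\noindent$(i)$ The operator $\beta$ is of trace class, and
\[
|\Det(P+m^2-i0)|^2=\det(1+J\beta^*J\beta).
\]
$(ii)$ If $d$ is even and $P=-\mathsf D^2$, then
\[
|\Det(P+m^2-i0)|=\det(1-\beta_{\mathsf D}^*\beta_{\mathsf D}).
\]
\end{thm}

The quantities $\det(1+\beta^*\beta)^{-1}$ and $\det(1-\beta_{\mathsf D}^*\beta_{\mathsf D})$ are the probabilities that a charged scalar field and a Dirac field, respectively, stay in the vacuum. Thus Theorem \ref{T2} is the modulus of \eqref{SD} in both cases.

Finally, we consider the phase. Let $\Omega$ be the vacuum in the Fock space of the free charged scalar field. The scattering operator determines a unitary operator on this space only up to a factor of modulus one (see subsection \ref{Fock}).

\begin{thm}\label{T3}
Let $J=1$ and $m>0$. There is a unique unitary implementer $\mathbb S(P)$ of $S$ such that
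\[
(\Omega,\mathbb S(P)\Omega)=\Det(P+m^2-i0)^{-1}.
\]
It satisfies Bogoliubov's causal factorization
\[
\mathbb S(P+P_++P_-)=\mathbb S(P+P_+)\,\mathbb S(P)^{-1}\,\mathbb S(P+P_-)
\]
whenever the coefficients of $P_\pm$ are supported in $\{\pm(t-t_0)\geq0\}$ for some $t_0$, and all four operators satisfy our assumptions with $J=1$.
\end{thm}

\begin{rem}
The perturbations $P_\pm$ may change the metric. For compactly supported perturbations, the existence of some causal choice of phases is due to \cite{BF}. The point of Theorem \ref{T3} is that the spectral theory of $P$ supplies such a choice.
\end{rem}

\subsection{Outline of the proof}

The difference of two resolvents of wave operators is in general not even compact, so the elliptic theory of relative determinants \cite{Mu} does not apply.

\noindent\textbf{Construction of the determinant.} We write $(P-z)w=0$ as a first order system in $t$ and decouple the two frequencies up to a smoothing term. Such a decoupling is classical. It was used for Feynman propagators in \cite{GW}, and with a large parameter in \cite{DW}. We need a change of variables which is holomorphic in $z$, exactly invertible, and exactly preserves the charge. We obtain it as a product of unipotent matrices. It shows that the resolvent at equal times is a parameter-elliptic pseudodifferential operator on $\re^n$, up to a remainder whose trace norm is integrable in $t$.

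\noindent\textbf{The Schwinger--DeWitt formula.} The main step is the exact factorization
\begin{equation}\label{factor}
\Det(P-z)=e^{\ell(z)}\,\fd(z).
\end{equation}
Here $\ell$ is the time integral of a regularized trace on the slices, and $\fd$ is a Fredholm determinant. To prove \eqref{factor}, we differentiate in $z$ until the trace of a commutator vanishes, an idea due to Melrose \cite{Me}. Conservation of the charge makes $\ell(-m^2)$ purely imaginary, and a formula of Jost--Pais type \cite{JP,GM} expresses $\fd(-m^2)$ through $S$. This gives Theorem \ref{T2}. Theorem \ref{T3} follows because $\ell$ is local in time.

\subsection{Future works}

We do not treat $m=0$, where infrared divergences may occur, or $\mu\leq d$, where further subtractions are needed. For the Dirac field we identify only the modulus of the determinant.

\subsection{Notation}

We write $\co_+=\{\Im z>0\}$, $\jap x=(1+|x|^2)^{1/2}$, $\dot X=\pa_tX$ and $X_z=\pa_zX$. Powers are principal branches, and inner products are linear in the right variable. The trace class is $\mathfrak S_1$, and $\det_2$ is the modified Fredholm determinant of Hilbert--Schmidt operators \cite[Chapter 9]{Si}. For $2\times2$ block matrices, $\pi_1=\diag(1,0)$, $\pi_2=\diag(0,1)$ and $\sigma=\pi_1-\pi_2$.

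\section{Preliminary}

\subsection{Symbols with a parameter}

For $0<\delta<1$, set
\[
Z_\delta=\{z\mid |z|\geq\delta,\ |\arg(-z)|\leq\pi-\delta\},\qquad Z_\delta^+=Z_\delta\cap\{\Im z\geq0\}.
\]
Let $\eta$ be the variable dual to $y$ and $\lambda=(|\eta|^2+|z|)^{1/2}$. We identify functions of $(\eta,z)$ with Fourier multipliers. Let $\cH^j$ be $H^j(\re^n)$ with the norm $\|u\|_j=\|\lambda^ju\|_{L^2}$, and put $\tn X_j=\|\lambda^jX\lambda^j\|_{\mathfrak S_1}$. Then
\begin{equation}\label{gain}
\|X\|_{\mathfrak S_1}\leq|z|^{-j}\tn X_j\qquad(j\geq0).
\end{equation}

Let $\Op$ be the Weyl quantization in $(y,\eta)$. We denote by $\Psi^l_\mu$ the set of families $\Op(a)(t,z)$ whose matrix-valued symbol has the following properties. It is holomorphic in $z\in\co\setminus[0,\infty)$. It satisfies
\[
|\pa_x^\alpha\pa_\eta^{\alpha'}\pa_z^ja(x,\eta,z)|\leq C\jap x^{-\mu}\lambda^{l-|\alpha'|-2j}\quad\text{on each }Z_\delta .
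\]
It has an asymptotic expansion, with respect to these estimates, in terms homogeneous of degrees $l,l-1,\dots$ under $(\eta,z)\mapsto(c\eta,c^2z)$.

Let $\Psi^l$ consist of the sums $X=X^0+X^1$, where $X^1\in\Psi_\mu^l$ and $X^0$ is a Fourier multiplier, independent of $t$, whose symbol has the same properties with $\mu=0$. We call $X^0$ the free part. We also set
\[
X^\dagger(z)=JX(\bar z)^*J,
\]
where $J$ acts on each block, and we use the same notation for symbols.

\begin{lem}\label{calc}
The following hold uniformly in $t\in\re$ and $z\in Z_\delta$.

\noindent$(i)$ We have $\Psi^l\Psi^{l'}\subset\Psi^{l+l'}$, with the usual symbol expansion, and $(XY)^0=X^0Y^0$. Moreover, $\pa_t\Psi^l\subset\Psi_\mu^l$ and $\pa_z\Psi^l\subset\Psi^{l-2}$.

\noindent$(ii)$ An element of $\Psi^l$ is bounded from $\cH^{j+l}$ to $\cH^j$. Its norm is $O(\jap t^{-\mu})$ if it belongs to $\Psi_\mu^l$.

\noindent$(iii)$ If $X\in\Psi^l_\mu$ and $l+2j<-n$, then $\tn X_j\leq C\jap t^{n-\mu}$. If $X\in\Psi_\mu^l$, $Y\in\Psi^{l'}$ and $l+l'<-n$, then $\tr XY=\tr YX$.

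\noindent$(iv)$ If $X\in\Psi_\mu^l$ and $l<-n$, then its kernel on the diagonal has an expansion $\sum_{j\geq0}c_j(x)(-z)^{(l+n-j)/2}$ in $L^1(\re^d)$ as $|z|\to\infty$.
\end{lem}

Parts $(i)$ and $(ii)$ are the calculus of \cite[\S\S18.4--18.6]{Ho} for the metric $dy^2+\lambda^{-2}d\eta^2$. For fixed $z$, the estimates use only derivatives in $(y,\eta)$, so they also apply to non-holomorphic symbols such as $\lambda^j$. Part $(iii)$ follows from the bound of the trace norm by the $L^1$-norms of finitely many derivatives of the symbol \cite[Theorem 9.4]{DS}. Part $(iv)$ follows by integrating the homogeneous terms in $\eta$ and using $\mu>d$.

\subsection{A Mellin transform}

For a holomorphic function $f$ near the ray $z+i[0,\infty)$, possibly vector-valued, set
\[
\cM_N[f](s,z)=\frac1{\Gamma(s)\Gamma(N+1-s)}\int_0^{-i\infty}\rho^{N-s}f(z-\rho)\,d\rho .
\]
With $R(z)=(P-z)^{-1}$, formula \eqref{power} reads $(P-z)^{-s}=\cM_N[\pa_z^NR](s,z)$.

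\begin{lem}\label{Mellin}
$(i)$ If $f(w)=O(|w|^{-a-N-1})$ on the ray, then $\Gamma(s)\cM_N[f]$ is holomorphic in $-a<\Re s<N+1$. If also $\pa f=O(|w|^{-a-N-2})$, then $\cM_{N+1}[\pa f]=\cM_N[f]$ there.

\noindent$(ii)$ For $f(w)=(-w)^{-a-N-1}$, we have
\[
\cM_N[f](s,z)=\frac{\Gamma(s+a)}{\Gamma(s)\Gamma(N+1+a)}(-z)^{-a-s}.
\]
$(iii)$ If $\pa^jf=O(|w|^{-j-1})$ on the ray for all $j$, then $\pa_s\cM_N[\pa^{N+1}f](0,z)=f(z)$.
\end{lem}

\begin{proof}
Part $(i)$ is an integration by parts, and $(ii)$ is the beta integral. In $(iii)$, the left hand side equals $\frac1{N!}\int\rho^N(\pa^{N+1}f)(z-\rho)d\rho$, and we integrate by parts $N$ times.
\end{proof}

\subsection{Reduction to a system}

By Assumption \ref{A1}, the principal symbol of $P$ has the form
\[
p=-\nu^{-2}(\tau-b\cdot\eta)^2+h(x,\eta),
\]
where $\nu>0$ and $h$ is a positive definite quadratic form in $\eta$. The functions $\nu-1$ and $b$, and the coefficients of $h-|\eta|^2$, lie in $\mathcal B^{-\mu}$. Completing the square in $D_t$, we obtain
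\[
\nu(P-z)\nu=\nabla_t^2+L-z\nu^2,\qquad\nabla_t=\pa_t-iB .
\]
Here $B=\Op(b\cdot\eta+b_0)$ with a matrix $b_0\in\mathcal B^{-\mu}$, and $L$ is a differential operator in $y$ with principal symbol $\nu^2h$ and free part $-\Delta_y$. Assumption \ref{A2} gives $B^\dagger=B$ and $L^\dagger=L$.

Put $w=\nu u$ and $\psi=(u,\nabla_tu)$. Then $(P-z)w=f$ is equivalent to
\begin{equation}\label{sys}
\dot\psi=H\psi+\begin{pmatrix}0\\ \nu f\end{pmatrix},\qquad H=\begin{pmatrix}iB&1\\-L+z\nu^2&iB\end{pmatrix}.
\end{equation}
Conservation of the charge is the identity
\[
H^\dagger Q+QH=0,\qquad Q=\begin{pmatrix}0&i\\-i&0\end{pmatrix}.
\]
We set $\omega=\nu(h-z)^{1/2}$ and $\omega_0=(|\eta|^2-z)^{1/2}$. On $Z_\delta$, both $|\omega|$ and $\Re\omega$ are comparable to $\lambda$. The free system is diagonalized by
\[
T_0=\diag(\omega_0^{-\frac12},\omega_0^{\frac12})\,C_0,\qquad C_0=\frac1{\sqrt2}\begin{pmatrix}1&1\\-i&i\end{pmatrix}.
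\]
Indeed, $T_0^{-1}H^0T_0=-i\omega_0\sigma$ and $T_0^\dagger QT_0=\sigma$.

\section{Structure of the resolvent}

In what follows, we fix an integer $k\geq n+5$, which may be arbitrarily large. We also fix $\kappa\in(\frac12,1]$ with $2\kappa\leq\mu-n$.

\subsection{Diagonalization}

\begin{prop}\label{diagon}
There is $T(t,z)$, with $T_0^{-1}T$ and $T^{-1}T_0$ in $1+\Psi_\mu^0$, such that
\[
\tilde H:=T^{-1}HT-T^{-1}\dot T=H_\circ+V,\qquad H_\circ=\diag(H_1,H_2),
\]
has the following properties.

\noindent$(i)$ $H_\circ-\Op(ib\cdot\eta-i\omega\sigma)\in\Psi^0_\mu$, and $V\in\Psi_\mu^{-2k-d}$ is off-diagonal. In particular,
\begin{equation}\label{V}
\tn{V(t)}_k\leq C\jap t^{-2\kappa}.
\end{equation}
$(ii)$ $\tilde H^\dagger\sigma+\sigma\tilde H=0$. In particular, $H_j^\dagger=-H_j$.

\noindent$(iii)$ $T(t,\cdot)$ and $\tilde H(t,\cdot)$ depend only on the coefficients of $P$ and their derivatives on the slice $\{t\}\times\re^n$.
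\end{prop}

\begin{proof}
We construct $T$ with $T^\dagger QT=\sigma$. This implies $(ii)$, since then
\[
\tilde H^\dagger\sigma+\sigma\tilde H=T^\dagger(H^\dagger Q+QH)T-\pa_t(T^\dagger QT)=0 .
\]

Let $\theta=\omega_0^{1/2}\omega^{-1/2}$, and set
\[
G=\begin{pmatrix}1&\Op(\theta)\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-\Op(\theta^{-1})&1\end{pmatrix}
\begin{pmatrix}1&\Op(\theta)\\0&1\end{pmatrix}
\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Each factor preserves $Q$ and has an explicit inverse. Hence $G^\dagger QG=Q$ and $G^{\pm1}\in1+\Psi_\mu^0$. The principal symbol of $G$ is $\diag(\theta,\theta^{-1})$. We start with $T=\diag(\omega_0^{-1/2},\omega_0^{1/2})GC_0$. The corresponding $\tilde H\in\Psi^1$ has free part $-i\omega_0\sigma$ and principal symbol $ib\cdot\eta-i\omega\sigma$.

Suppose now that the off-diagonal part of $\tilde H$ lies in $\Psi_\mu^{-l}$, $l\geq0$, with principal symbol $v_l$. Put $q=(2i\omega)^{-1}\sigma v_l$. By $(ii)$ we have $v_l^\dagger=v_l$, and hence $q^\dagger\sigma+\sigma q=0$. The matrices
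\[
\mathsf n_j=\begin{pmatrix}i&i^{j}\\ i^{-j}&-i\end{pmatrix},\qquad j=0,1,2,
\]
satisfy $\mathsf n_j^2=0$ and $\mathsf n_j^*\sigma+\sigma\mathsf n_j=0$, and they span $\mathfrak{su}(1,1)$. Thus $q=\sum_jq_j\mathsf n_j$ with $r\times r$ symbols $q_j=q_j^\dagger$. Define
\[
Y=\prod_{j=0}^2\big(1+\Op(q_j)\mathsf n_j\big).
\]
Each factor preserves $\sigma$ and has the inverse $1-\Op(q_j)\mathsf n_j$. Therefore $Y^\dagger\sigma Y=\sigma$ and $Y^{\pm1}\in1+\Psi_\mu^{-l-1}$.

Replacing $T$ by $TY$ adds $Y^{-1}[\tilde H,Y]-Y^{-1}\dot Y\in\Psi_\mu^{-l}$ to $\tilde H$. The principal symbol of this term is $-i\omega[\sigma,q]=-v_l$. Hence the new off-diagonal part lies in $\Psi_\mu^{-l-1}$. Finitely many steps give $(i)$, and each step respects $(iii)$.
\end{proof}

\subsection{The decoupled evolution}

For fixed $z$, the operators $H_j$ are of first order, with scalar principal part and bounded real part. They generate propagators $U_j(t,t')$ on every Sobolev space \cite[\S23.1]{Ho}. These are holomorphic in $z$, because $\pa_zH_j$ is bounded. Set $U_\circ=\diag(U_1,U_2)$ and
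\[
E_\circ(t,t')=U_\circ(t,t')\big(1_{t>t'}\pi_1-1_{t<t'}\pi_2\big).
\]
We identify such kernels with integral operators in $t$.

\begin{lem}\label{prop}
Let $j\in\re$ and $N\geq0$.

\noindent$(i)$ For $z\in Z_\delta^+$, we have $\|\pa_z^NE_\circ(t,t')\|_{\cH^j\to\cH^{j+N}}\leq C\jap{t-t'}^N$.

\noindent$(ii)$ If in addition $\Im z\geq\delta$, then
\[
\|E_\circ(t,t')\|_{\cH^{j+2}\to\cH^j}\leq C\jap{t-t'}^{-2},\qquad
\|E_\circ\|_{L^2(\re;\cH^{1/2})\to L^2(\re;\cH^{-1/2})}\leq\frac C{\Im z}.
\]
$(iii)$ For $z<0$, $U_\circ(t,t')$ is bounded on $\cH^j$ uniformly in all $t,t'$.
\end{lem}

\begin{proof}
We have $\Im\omega=-\nu^2\Im z/(2\Re\omega)$. For small $c>0$, the function
\[
q=\big(\nu^2(2\Re\omega)^{-1}-c\lambda^{-1}\big)^{1/2}
\]
is a real symbol of order $-\frac12$. It differs from an $x$-independent symbol by one with the weight $\jap x^{-\mu}$. Hence $\|\Op(q^2)-\Op(q)^2\|\leq C\jap t^{-\mu}|z|^{-1}$, and so
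\[
\Op(\Im\omega)\leq-c\,\Im z\,\lambda^{-1}+C\jap t^{-\mu}\qquad(z\in Z_\delta^+).
\]
Moreover, $\lambda^jH_1\lambda^{-j}-H_1=O(\jap t^{-\mu})$ on $L^2$, since $\lambda$ commutes with $H_1^0$. Thus a solution of $\dot u=H_1u+f$ satisfies
\begin{equation}\label{energy}
\frac d{dt}\|u\|_j^2\leq-2c\,\Im z\,\|u\|_{j-\frac12}^2+C\jap t^{-\mu}\|u\|_j^2+2\|u\|_{j-\frac12}\|f\|_{j+\frac12}.
\end{equation}
The same holds for $H_2$ with time reversed, and in both time directions if $z<0$. Gronwall's inequality gives $(i)$ for $N=0$, the second estimate in $(ii)$, and $(iii)$. Since $\pa_z^lH_\circ\in\Psi^{-l}$ for $l\geq1$, differentiating Duhamel's formula gives $(i)$ for all $N$.

For $f=0$ and $t>t'$, \eqref{energy} also gives
\[
(t-t')\|u(t)\|_{j-\frac12}^2\leq C\int_{t'}^t\|u(t'')\|^2_{j-\frac12}dt''\leq\frac C{\Im z}\|u(t')\|_j^2 .
\]
Applying this on four consecutive subintervals of equal length proves the first estimate in $(ii)$.
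\end{proof}

\subsection{The resolvent kernel}

On $L^2(\re;L^2(\re^n;\co^{2r}))$, we define
\[
K(z)=\jap t^{\kappa}VE_\circ\jap t^{-\kappa},\qquad\fd(z)=\det{}_2(1-K(z)).
\]
By \eqref{gain}, \eqref{V} and Lemma \ref{prop}, we have
\[
\|K(t,t')\|_{\mathfrak S_1}\leq C|z|^{-k}\jap t^{-\kappa}\jap{t'}^{-\kappa}\quad\text{on }Z_\delta^+ .
\]
Hence $K$ is Hilbert--Schmidt. By dominated convergence, $\fd$ is holomorphic in $\co_+$ and continuous on $\co_+\cup(-\infty,0)$, and
\begin{equation}\label{dsmall}
\fd(z)=1+O(|z|^{-k})\quad\text{on }Z_\delta^+ .
\end{equation}

Let $\Lambda$ be a closed subset of $Z_\delta\cap\{\Im z\geq\delta\}$ on which $\fd\neq0$. Then $(1-K)^{-1}$ is uniformly bounded on $\Lambda$. Define
\[
F=E_\circ\jap t^{-\kappa}(1-K)^{-1}\jap t^\kappa VE_\circ,\qquad E=E_\circ+F .
\]
The kernel $E(t,t')$ is uniformly bounded on $L^2(\re^n)$, by the Cauchy--Schwarz inequality in the intermediate variables. We have
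\begin{equation}\label{F}
F=E_\circ VE=EVE_\circ=E_\circ VE_\circ+E_\circ VEVE_\circ .
\end{equation}
In particular, $E$ is a two-sided Green's kernel of $\pa_t-\tilde H$.

We insert \eqref{V} and Lemma \ref{prop} into the last expression in \eqref{F}. The decay of the left factor $E_\circ$ bounds $\tn{F(t,t')}_{k-2}$ by $C\jap t^{-2\kappa}$. The decay of the right factor bounds it by $C\jap{t'}^{-2\kappa}$. Thus
\begin{equation}\label{Fest}
\tn{F(t,t')}_{k-2}\leq C\jap t^{-\kappa}\jap{t'}^{-\kappa}\qquad(z\in\Lambda).
\end{equation}
By dominated convergence, $F(t,t')$ is continuous in $(t,t')$ and holomorphic in $z$.

\begin{prop}\label{res}
Let $z\in\co_+$. If $\fd(z)=0$, then $z$ is an eigenvalue of $P$. Otherwise $z$ lies in the resolvent set, and $R(z)=(P-z)^{-1}$ has the kernel
\begin{equation}\label{R}
R(t,t';z)=\nu(t)\big[T(t)E(t,t')T(t')^{-1}\big]_{12}\,\nu(t').
\end{equation}
Moreover, $\|R(z)\|\leq C/\Im z$ on $\Lambda$.
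\end{prop}

\begin{proof}
If $\fd(z)=0$, take $f\neq0$ with $Kf=f$. Then $\phi=E_\circ\jap t^{-\kappa}f$ is nonzero and bounded in $t$, and $\phi=E_\circ V\phi$. By Lemma \ref{prop} $(ii)$, we have $\phi\in L^2(\re;H^{k-2})$. Thus $\nu(T\phi)_1$ is an $L^2$-eigenfunction of $P$.

Let $\fd(z)\neq0$. The first row of $T$ and the second column of $T^{-1}$ are of order $-\frac12$. Hence Lemma \ref{prop} $(ii)$ and \eqref{Fest} show that \eqref{R} defines an operator of norm at most $C/\Im z$. By \eqref{sys}, it is a right inverse of $P-z$.

It remains to prove injectivity. Suppose that $u\in L^2$ and $(\nabla_t^2+L-z\nu^2)u=0$. The distribution $\dot u-2iBu$ belongs to $H^{-1}(\re;H^{-1})$, and by the equation its time derivative belongs to $L^2(\re;H^{-2})$. Hence it lies in $L^2(\re;H^{-2})$. Therefore $\phi=T^{-1}(u,\nabla_tu)$ lies in $L^2(\re;H^{-3/2})$ and solves $\dot\phi=\tilde H\phi$.

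Then $\chi=\phi-E_\circ V\phi$ lies in the same space and solves $\dot\chi=H_\circ\chi$. By Lemma \ref{prop} $(i)$, we have $\|\chi_1(t)\|_{-5/2}\leq C\|\chi_1(t')\|_{-5/2}$ for all $t'<t$. Square integrability forces $\chi_1=0$, and similarly $\chi_2=0$. Thus $\jap t^\kappa V\phi\in\ker(1-K)=\{0\}$, and $\phi=E_\circ V\phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1} $(i)$]
The first statement follows from Proposition \ref{res} and \eqref{dsmall}. Let $J=1$. The complex conjugate of $P$ satisfies the same assumptions, so $P\mp i\rho$ are both injective for large $\rho>0$. Hence the symmetric operator $P|_{C_c^\infty}$ has deficiency indices $(0,0)$, and its adjoint $P$ is self-adjoint.
\end{proof}

\section{Zeta function and determinant}

In this section, $z$ is regular and $N\geq d$. We choose $\Lambda$ so that it contains the disc of radius $\varepsilon\jap\rho$ about each point $z+i\rho$, $\rho\geq0$, for some $\varepsilon>0$. By Cauchy's estimate, each derivative of a bounded holomorphic function on $\Lambda$ then gains a factor $\jap\rho^{-1}$ on the ray. We write $R_0(z)=(P_0-z)^{-1}$, and we take the branch of $\log\fd$ which tends to $0$ along the ray.

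Theorem \ref{T1} rests on two propositions, which are proved in the subsections below.

\begin{prop}\label{kernel}
Let $w=z+i\rho$ with $\rho\geq0$.

\noindent$(i)$ The kernel of $\pa_w^NR(w)$ is continuous, and it is $O(\jap\rho^{(n-N-1)/2})$ locally uniformly in $(x,x')$.

\noindent$(ii)$ The function $\tr\pa_w^N(R-R_0)(x,x;w)$ belongs to $L^1(\re^d)$. As $\rho\to\infty$, it has in this space the expansion
\begin{equation}\label{exp}
\frac i{(4\pi)^{d/2}}\sum_{j\geq0}\big(a_j|g|^{\frac12}-r\delta_{j0}\big)\,\Gamma\big(N+1+j-\tfrac d2\big)(-w)^{\frac d2-j-N-1}.
\end{equation}
\end{prop}

We denote the integral of this function over $\re^d$ by $\Theta_N(w)$. We also set
\begin{equation}\label{Phi}
\Phi_N(w)=\int_\re\tr\pa_w^{N+1}(H_1-H_1^0)(t,w)\,dt .
\end{equation}

\begin{prop}[Trace identity]\label{trace}
On the ray $z+i[0,\infty)$, we have
\[
\Theta_N=\Phi_N-\pa^{N+1}\log\fd .
\]
\end{prop}

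\begin{proof}[Proof of Theorem \ref{T1} $(ii)$ and $(iii)$]
Let $\frac{N+d}2<\Re s<N+1$. These strips, for $N\geq d$, cover $\Re s>d$. By Proposition \ref{kernel} $(i)$, the kernels in \eqref{power} can be integrated locally uniformly, so $(P-z)^{-s}$ has a continuous kernel. By Proposition \ref{kernel} $(ii)$ and Fubini's theorem, $\zeta$ converges absolutely and
\[
\zeta(s,z)=\cM_N[\Theta_N](s,z).
\]
By Lemma \ref{Mellin} $(i)$, the right hand side is holomorphic in $\frac d2<\Re s<N+1$ and independent of $N$. Inserting the first $M$ terms of \eqref{exp} and using Lemma \ref{Mellin} $(ii)$ produces $\zeta_M$. The remainder, multiplied by $\Gamma(s)$, is holomorphic in $\frac d2-M<\Re s<N+1$. This proves $(ii)$.

The function $\Phi_N$ is holomorphic in $\co\setminus[0,\infty)$. By Lemma \ref{calc} $(iv)$, it has on each $Z_\delta$ an expansion in the powers $(-w)^{(d-j)/2-N-1}$. Hence Lemma \ref{Mellin} shows that $\cM_N[\Phi_N]$ continues meromorphically to $\Re s<N+1$ and is holomorphic at $s=0$. It also shows that
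\begin{equation}\label{ell}
\ell(z):=-\pa_s\cM_N[\Phi_N](0,z)
\end{equation}
is holomorphic in $\co_+$ and continuous up to $(-\infty,0)$.

By Proposition \ref{trace}, \eqref{dsmall} and Lemma \ref{Mellin} $(iii)$,
\[
-\pa_s\zeta(0,z)=\ell(z)+\log\fd(z).
\]
This is the factorization \eqref{factor}. It provides the required extension, and Proposition \ref{res} identifies the zeros.

Finally, take $k\geq M>\frac d2$. By Proposition \ref{trace} and \eqref{dsmall}, the expansions of $\Phi_N$ and $\Theta_N$ agree modulo $O(|w|^{d/2-M-N-1})$. For $\Phi_N$ this remainder estimate holds on all of $Z_\delta$, so the remainder contributes $O(m^{d-2M})$ to $\ell(-m^2)$. Together with $\fd(-m^2)=1+O(m^{-2k})$, this completes the proof.
\end{proof}

\subsection{The kernel on the diagonal}

\begin{proof}[Proof of Proposition \ref{kernel}]
We split \eqref{R} according to $E=E_\circ+F$.

Consider first the part containing $E_\circ$, and put $j=\frac{N+1}2>\frac n2$. By Lemma \ref{prop} $(i)$, its $N$-th derivative in $w$ is bounded from $\cH^{-j}$ to $\cH^j$, locally uniformly in $(t,t')$. It is strongly continuous in $(t,t')$. This holds also across $t=t'$, because the jump of $TE_\circ T^{-1}$ is the identity, whose entry $12$ vanishes. The map $y\mapsto\delta_y$ is continuous into $\cH^{-j}$, and $\|\delta_y\|_{-j}^2=C|w|^{n/2-j}$. This proves $(i)$ for the first part.

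By \eqref{Fest}, the part containing $F$ is bounded from $H^{-n}$ to $H^n$ uniformly on $\Lambda$. Its $N$-th derivative is therefore $O(\jap\rho^{-N})$ between these spaces, and $(i)$ follows.

At equal times, \eqref{R} reads
\begin{equation}\label{Rtt}
R(t,t)=\nu\,[T\pi_1T^{-1}]_{12}\,\nu+\nu\,[TF(t,t)T^{-1}]_{12}\,\nu .
\end{equation}
The first term lies in $\Psi^{-1}$, and its free part is $\frac i2\omega_0^{-1}=R_0(t,t)$. Hence Lemma \ref{calc} $(iv)$ applies to the $N$-th derivative of the difference.

By \eqref{gain} and \eqref{Fest}, the $N$-th derivative of the second term has trace norm $O(\jap t^{-2\kappa}\jap\rho^{2-k-N})$. The trace norm dominates the $L^1$-norm of a continuous kernel on the diagonal, and $2\kappa>1$. Since $k$ is arbitrary, we obtain a full expansion in $L^1(\re^d)$. Its coefficients are computed in Appendix \ref{App}.
\end{proof}

\subsection{The trace identity}

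\begin{proof}[Proof of Proposition \ref{trace}]
We write $z$ for the variable on the ray.

\noindent\emph{Step 1.} We first show that
\begin{equation}\label{dlog}
\pa_z\log\fd=-\int_\re\tr\big(\tilde H_z(t)F(t,t)\big)dt .
\end{equation}
The derivative of a modified determinant is
\[
\pa_z\log\fd=-\tr\big[((1-K)^{-1}-1)K_z\big].
\]
Here $(1-K)^{-1}-1=\jap t^\kappa VE\jap t^{-\kappa}$, and Duhamel's formula gives
\[
K_z=\jap t^\kappa\big(V_zE_\circ+VE_\circ(H_\circ)_zE_\circ\big)\jap t^{-\kappa}.
\]
The trace of a product of two Hilbert--Schmidt kernels is the double integral of the pointwise trace. By \eqref{V} and Lemma \ref{prop} $(ii)$, all the resulting integrals converge absolutely, so we may permute the factors cyclically. We obtain
\[
-\pa_z\log\fd=\int\tr\big(V_z\,(E_\circ VE)(t,t)\big)dt+\int\tr\big((H_\circ)_z\,(E_\circ VEVE_\circ)(t,t)\big)dt .
\]
Since $E_\circ VE_\circ$ is off-diagonal, its product with $(H_\circ)_z$ has trace zero. Thus \eqref{F} gives \eqref{dlog}.

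\noindent\emph{Step 2.} Put $\Pi(t)=\pi_1+F(t,t)=E(t+0,t)$. Since $E$ is a two-sided Green's kernel, $\dot\Pi=[\tilde H,\Pi]$. Let $X=T^{-1}T_z\in\Psi^{-2}$. Differentiating the definition of $\tilde H$ gives
\[
\tilde H_z=T^{-1}H_zT+[\tilde H,X]-\dot X .
\]
Combining these two identities, we find
\begin{equation}\label{key}
\tilde H_z\Pi=T^{-1}H_zT\Pi+[\tilde H,X\Pi]-\pa_t(X\Pi).
\end{equation}

Each term of \eqref{key} is an element of $\Psi^2$ plus terms containing one factor $F(t,t)$. For such a family $Y$, let $Y^0$ be the free part of the pseudodifferential summand, and set
\[
\Tr_NY=\int_\re\tr\pa_z^N(Y-Y^0)\,dt .
\]
This converges by Lemma \ref{calc} $(iii)$ and \eqref{Fest}, because $2-2N<-n$.

The functional $\Tr_N$ is cyclic on the products which occur here. For pseudodifferential factors, write
\[
[Y_1,Y_2]-[Y_1,Y_2]^0=[Y_1-Y_1^0,Y_2]+[Y_1^0,Y_2-Y_2^0],
\]
and apply the Leibniz rule and Lemma \ref{calc} $(iii)$. For terms containing $F$, cyclicity follows from \eqref{Fest}. Hence $\Tr_N[\tilde H,X\Pi]=0$. We also have $\Tr_N\pa_t(X\Pi)=0$, because $\tr\pa_z^N(X\Pi-X^0\pi_1)$ tends to $0$ as $|t|\to\infty$.

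The only nonzero entry of $H_z$ is $(H_z)_{21}=\nu^2$. By cyclicity and \eqref{Rtt},
\[
\Tr_N(T^{-1}H_zT\Pi)=\Tr_N\big(\nu^2[T\Pi T^{-1}]_{12}\big)=\Tr_NR(t,t)=\Theta_N .
\]
On the other hand, \eqref{dlog} gives
\[
\Tr_N(\tilde H_z\Pi)=\Tr_N(\pa_zH_1)-\pa_z^{N+1}\log\fd=\Phi_N-\pa_z^{N+1}\log\fd .
\]
Applying $\Tr_N$ to \eqref{key} completes the proof.
\end{proof}

\section{The Schwinger--DeWitt formula}

In this section, $z=-m^2$, so that $X^\dagger=JX^*J$. Fix $t_0\in\re$.

By Lemma \ref{prop} $(iii)$, $U_\circ$ is uniformly bounded on every $H^j$. Moreover, $H_\circ+i\omega_0\sigma=O(\jap t^{-\mu})$ from $H^{j+1}$ to $H^j$. Cook's argument shows that the strong limits
\[
W_\pm=\lim_{t\to\pm\infty}e^{it\omega_0\sigma}U_\circ(t,t_0),
\]
and those of the inverses, exist on every $H^j$. The operators $W_\pm$ are diagonal, and $W_\pm^\dagger=W_\pm^{-1}$.

Let $I(t,t')$ be the propagator generated by
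\[
\mathcal V(t)=U_\circ(t_0,t)V(t)U_\circ(t,t_0).
\]
This generator is off-diagonal, $\tn{\mathcal V(t)}_k$ is integrable, and $\mathcal V^\dagger\sigma+\sigma\mathcal V=0$. Hence $I=I(\infty,-\infty)$ exists, and
\[
\tn{I-1}_k<\infty,\qquad I^\dagger\sigma I=\sigma .
\]

The solutions of the homogeneous system \eqref{sys} are $\psi(t)=T(t)U_\circ(t,t_0)I(t,t_0)\phi$. As $|t|\to\infty$, we have $T_0^{-1}T(t)\to1$ in norm, and the difference of $(w,\dot w)$ and $\psi$ tends to $0$ in $H^{1/2}\oplus H^{-1/2}$. This proves the asymptotics \eqref{free}, together with the formula
\begin{equation}\label{S}
S=W_+IW_-^{-1}.
\end{equation}

\subsection{The modulus}

\begin{prop}\label{Jost}
We have $\ell(-m^2)\in i\re$ and $\fd(-m^2)=\det I_{22}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T2} $(i)$ assuming Proposition \ref{Jost}]
By \eqref{S}, $\beta$ is of trace class. The entry $22$ of $I^\dagger\sigma I=\sigma$ reads $I_{22}^\dagger I_{22}=1+I_{12}^\dagger I_{12}$. Since $\det I_{22}^\dagger=\overline{\det I_{22}}$, the factorization \eqref{factor} and \eqref{S} give
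\[
|\Det(P+m^2-i0)|^2=|\det I_{22}|^2=\det(1+I_{12}^\dagger I_{12})=\det(1+\beta^\dagger\beta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Jost}]
Since $H_1^\dagger=-H_1$, the function $\Phi_N$ is purely imaginary on $(-\infty,0)$. For $\frac d2<s<N+1$, we can rotate the contour in $\cM_N[\Phi_N](s,-m^2)$ to $\rho>0$. This shows that it is purely imaginary for such $s$. By meromorphic continuation, the same is true for real $s$ near $0$. Hence $\ell(-m^2)\in i\re$.

For the second statement, we follow the argument for semi-separable kernels in \cite{GM}. Conjugating $K$ by $U_\circ(t,t_0)$ turns its kernel into
\[
\jap t^\kappa\,\mathcal V(t)(1_{t>t'}-\pi_2)\jap{t'}^{-\kappa}.
\]
We write this operator as $K_1-XY$, where $K_1$ is the part containing $1_{t>t'}$ and
\[
(Xf)(t)=\jap t^\kappa\,\mathcal V(t)\begin{pmatrix}0\\f\end{pmatrix},\qquad Y\phi=\int\jap t^{-\kappa}\phi_2(t)\,dt .
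\]
The operators $K_1$ and $X$ are Hilbert--Schmidt, and $Y$ is bounded. The Volterra operator $K_1$ is quasinilpotent, so $\det_2(1-K_1)=1$. The Dyson series gives
\[
Y(1-K_1)^{-1}X=I_{22}-1,\qquad YX=\int\mathcal V_{22}\,dt=0 .
\]
Put $K_2=(1-K_1)^{-1}XY$. Then $1-K_1+XY=(1-K_1)(1+K_2)$, and the product rule for $\det_2$ yields
\[
\fd(-m^2)=\det{}_2(1+K_2)\,e^{\tr K_1K_2}.
\]
By cyclicity, $\det_2(1+K_2)=\det_2I_{22}$, and $\tr K_1K_2=\tr(I_{22}-1-YX)=\tr(I_{22}-1)$. Hence $\fd(-m^2)=\det I_{22}$.
\end{proof}

\subsection{The Dirac field}\label{Dirac}

Let $d$ be even. Let $\gamma^0,\dots,\gamma^n$ be Dirac matrices with $\gamma^a\gamma^b+\gamma^b\gamma^a=-2g_0^{ab}$, where $\gamma^0$ is Hermitian and the others are anti-Hermitian. Choose an orthonormal frame with $e_0=\nu^{-1}(\pa_t-b\cdot\pa_y)$, such that the coefficients of $e_a-\pa_{x_a}$ lie in $\mathcal B^{-\mu}$. Define
\[
\mathsf D=|g|^{\frac14}\Big(i\sum_a\gamma^a\nabla_{e_a}\Big)|g|^{-\frac14},
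\]
where $\nabla$ is the spin connection coupled to the electromagnetic potential. Then $P=-\mathsf D^2$ has the form \eqref{P}, and it satisfies Assumption \ref{A2} with $J=\gamma^0$.

The equation $(\mathsf D\mp m)w=0$ is a symmetric hyperbolic system which conserves $\int\nu^{-1}|w|^2dy$. Its free Hamiltonian is $\mathsf h_\pm=\sum_{j\geq1}\gamma^0\gamma^jD_j\pm m\gamma^0$. By energy estimates and Cook's argument, it has a unitary scattering operator $S_\pm$, which is an automorphism of every $H^j$. Put
\[
\beta_\pm=1_{(0,\infty)}(\mathsf h_\pm)\,S_\pm\,1_{(-\infty,0)}(\mathsf h_\pm),
\]
so that $\beta_{\mathsf D}=\beta_+$.

\begin{proof}[Proof of Theorem \ref{T2} $(ii)$]
Let $\mathsf U$ send $(u_+,u_-)$ to the amplitudes $(f_1,f_2)$, as in \eqref{free}, of the free wave $w=e^{-it\mathsf h_+}u_++e^{-it\mathsf h_-}u_-$. It is invertible on $H^\infty$, since
\[
u_\pm=\frac1{2m}(m\pm\mathsf D_0)w\big|_{t=0},
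\]
where $\mathsf D_0$ is the free Dirac operator. Both $\mathsf U$ and $\mathsf U^{-1}$ are Fourier multipliers of order at most $\frac12$. The map $\mathsf U$ intertwines the positive and negative energy projections of $\mathsf h_+\oplus\mathsf h_-$ with $\pi_1$ and $\pi_2$.

A solution of $(\mathsf D\mp m)w=0$ also solves $(P+m^2)w=0$. Hence $S\mathsf U=\mathsf U(S_+\oplus S_-)$ on $H^\infty$. From $S^{-1}=\sigma S^\dagger\sigma$, we obtain
\[
\mathsf U^{-1}\diag(0,\beta^\dagger\beta)\,\mathsf U=-\mathsf U^{-1}\pi_2S^{-1}\pi_1S\pi_2\,\mathsf U=-\big(\beta_+^*\beta_+\oplus\beta_-^*\beta_-\big).
\]
We have $\tn{\beta^\dagger\beta}_1<\infty$, and $\mathsf U^{-1}\lambda^{-1}$ and $\lambda^{-1}\mathsf U$ are bounded. Therefore the left hand side is of trace class, and the conjugation does not change the Fredholm determinant.

The chirality matrix is unitary, anticommutes with $\mathsf D$, and intertwines $\mathsf h_+$ with $\mathsf h_-$. Thus $\beta_+$ and $\beta_-$ are unitarily equivalent, and
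\[
\det(1+\beta^\dagger\beta)=\det(1-\beta_{\mathsf D}^*\beta_{\mathsf D})^2 .
\]
Since $\|\beta_{\mathsf D}\|\leq1$, the assertion follows from Theorem \ref{T2} $(i)$.
\end{proof}

\subsection{The phase}\label{Fock}

Let $J=1$ and $\mathfrak h=L^2(\re^n;\co^r)$. On the symmetric Fock space over $\mathfrak h\oplus\overline{\mathfrak h}$, let $\mathsf a$ and $\mathsf b$ be the annihilation operators of particles and antiparticles. Put $\varphi(f)=\mathsf a(f_1)+\mathsf b^*(\bar f_2)$. A unitary operator $\mathbb U$ \emph{implements} $S$ if $\mathbb U^*\varphi(f)\mathbb U=\varphi(S^*f)$ for all $f$.

We use the following standard facts \cite{Ru}, \cite[Chapter 11]{DG}. Suppose that $S$ is invertible, $S^*\sigma S=\sigma$, and $S_{12}$ is Hilbert--Schmidt. Then $S$ has an implementer $\mathbb U$, unique up to a phase, and $\mathbb U\Omega$ is a multiple of $e(S_{12}S_{22}^{-1})$. Here, for an orthonormal basis $\{\varepsilon_j\}$ of $\mathfrak h$,
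\[
e(X)=\exp\Big(\sum_j\mathsf a^*(X\varepsilon_j)\mathsf b^*(\bar\varepsilon_j)\Big)\Omega,\qquad(e(X),e(Y))=\det(1-X^*Y)^{-1}.
\]

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\mathbb U$ and $\mathbb U'$ implement $S$ and $S'$, with vacuum expectations $c$ and $c'$. Then $\mathbb U'\mathbb U$ implements $S'S$. We apply the facts above to $\mathbb U\Omega$ and $\mathbb U'^*\Omega$, using $S'^{-1}=\sigma S'^*\sigma$. This gives
\[
|c|^{-2}=\det(S_{22}S_{22}^*),\qquad(\Omega,\mathbb U'\mathbb U\Omega)=c'c\,\det\big(S_{22}'^{-1}(S'S)_{22}S_{22}^{-1}\big)^{-1}.
\]
Hence each such $S\in1+\mathfrak S_1$ has a unique implementer $\mathbb M(S)$ with vacuum expectation $(\det S_{22})^{-1}$, and $\mathbb M(S'S)=\mathbb M(S')\mathbb M(S)$. The diagonal unitary operators $W_\pm$ have implementers $\mathbb W_\pm$ which fix $\Omega$.

Split the integral \eqref{Phi} at $t=t_0$. By \eqref{ell}, this splits $\ell(-m^2)$ into a future part $\ell_+$ and a past part $\ell_-$. Both are purely imaginary, by the proof of Proposition \ref{Jost}. Define the unitary operators
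\[
\mathbb S_+=e^{-\ell_+}\,\mathbb W_+\,\mathbb M(I(\infty,t_0)),\qquad\mathbb S_-=e^{-\ell_-}\,\mathbb M(I(t_0,-\infty))\,\mathbb W_-^{-1}.
\]
By \eqref{S}, $\mathbb S_+\mathbb S_-$ implements $S$. By Proposition \ref{Jost} and \eqref{factor}, its vacuum expectation is
\[
e^{-\ell(-m^2)}(\det I_{22})^{-1}=\Det(P+m^2-i0)^{-1}.
\]
This number is nonzero, so it fixes the phase. Thus $\mathbb S(P)=\mathbb S_+\mathbb S_-$ exists and is unique.

We use the same $k$ and $N$ for the four operators in the theorem. By Proposition \ref{diagon} $(iii)$, $\mathbb S_\pm$ depends only on the coefficients in $\{\pm(t-t_0)\geq0\}$. Therefore
\begin{align*}
\mathbb S(P+P_+)&=\mathbb S_+(P+P_+)\,\mathbb S_-(P),\\
\mathbb S(P+P_-)&=\mathbb S_+(P)\,\mathbb S_-(P+P_-),\\
\mathbb S(P+P_++P_-)&=\mathbb S_+(P+P_+)\,\mathbb S_-(P+P_-).
\end{align*}
Together with $\mathbb S(P)=\mathbb S_+(P)\mathbb S_-(P)$, these identities give the causal factorization.
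\end{proof}

\appendix

\section{The local coefficients}\label{App}

In this appendix, we identify the coefficients in \eqref{exp}. Let $\Im z>0$, and set
\[
\tau_1=b\cdot\eta-\omega,\qquad\tau_2=b\cdot\eta+\omega .
\]
These are the roots of $p-z$ in $\tau$, and $\Im\tau_1>0>\Im\tau_2$.

Consider formal sums of symbols which are homogeneous in $(\tau,\eta,z^{1/2})$ and rational in $\tau$, with poles only at $\tau_1$ and $\tau_2$. We multiply them by the Weyl product $\#$ in all the spacetime variables. In this algebra, $P-z$ and $\pa_t-\tilde H$ have unique inverses $e$ and $\tilde e$. By \eqref{sys},
\[
e=\nu\,\#\,[T\#\tilde e\#T^{-1}]_{12}\,\#\,\nu .
\]

Modulo terms of order at most $-2k-d-2$, the symbol $\tilde e$ is diagonal, and its $j$-th entry is the inverse of $\pa_t-H_j$. This entry has poles only at $\tau_j$. Its leading term is $(i\tau-i\tau_j)^{-1}$, and its other terms are $O(\tau^{-2})$. Hence $\frac1{2\pi}\oint\tilde e\,d\tau=\pi_1$ modulo the contribution of those remainder terms, where the loop encloses $\tau_1$ only.

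The symbols $T$ and $\nu$ do not depend on $\tau$, and derivatives in $\tau$ integrate to zero over the loop. Thus, modulo terms of order at most $-2k-d$, the symbol of the first term of \eqref{Rtt} is
\[
\frac1{2\pi}\oint e\,d\tau=\frac1{2\pi}\int_\re e\,d\tau .
\]
Consequently, the expansion of $\tr\pa_z^NR(x,x;z)$ is obtained by applying $(2\pi)^{-d}\int d\eta\int d\tau$ to each term of $\tr\pa_z^Ne$.

The symbol $e$ is given by the same recursion as the resolvent parametrix of a Riemannian operator \cite{Gi}. Its terms are sums of expressions $c(x)\xi^\alpha(p-z)^{-l}$, where $\xi=(\tau,\eta)$ and $c$ is a universal polynomial in the coefficients of $P$ and their derivatives.

Since $\omega$ lies in the open fourth quadrant, we may rotate the contour to $\tau=b\cdot\eta+i\tau'$, $\tau'\in\re$. Then $p$ becomes the positive form $\nu^{-2}\tau'^2+h$. The integral of $\xi^\alpha(p-z)^{-l}$ vanishes for odd $|\alpha|$. For even $|\alpha|$, it equals $i|g|^{1/2}$ times the same symmetrized product of the components of $g$, with the same constant and power of $-z$, as in Riemannian signature.

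In Riemannian signature, these integrals sum to
\[
(4\pi)^{-\frac d2}|g|^{\frac12}\sum_ja_j\,\Gamma\big(N+1+j-\tfrac d2\big)(-z)^{\frac d2-j-N-1},
\]
which is the Laplace transform of $\theta^N$ times the heat expansion. The equality of the coefficients with the covariant expressions $a_j$ is an algebraic identity in the jets of the coefficients of $P$, so it holds in every signature. Our expansion is therefore $i$ times this one. Subtracting the free term gives \eqref{exp}.

\end{document}
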